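\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem*{problem}{Problem}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calR}{\mathcal{R}}
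\newcommand{\calX}{\mathcal{X}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\pD}{{}^{\mathrm{p}}D}

\begin{document}

\title{Waring's problem with mixed exponents over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study representations of a polynomial over a finite field as $x_0^{k_0}+\cdots+x_s^{k_s}$, with summands of nearly minimal degree. A counting argument forces $\sum 1/k_i\geq 1$, while square-root cancellation in the circle method requires $\sum 1/k_i>2$. We prove that in large characteristic every polynomial of large degree is represented as soon as the sum of the reciprocals exceeds $1$ after two of them are deleted. For general leading coefficients we obtain the Hardy--Littlewood asymptotic formula with a power saving. The critical value of $\sum 1/k_i$ for large exponents is therefore $1$. In particular, $k+3$ powers of exponent $k$ suffice, as do a square, a cube, and a fourth, fifth and sixth power.
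\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Sums of powers}
\subsubsection{Strict representations}
Let $\bbF_q$ be a finite field of characteristic $p$, let $k_0,\ldots,k_s\geq 2$ be integers, and let $N$ be their least common multiple. For $f\in\bbF_q[t]$, consider the equation
\begin{equation}\label{eq:waring}
x_0^{k_0}+x_1^{k_1}+\cdots+x_s^{k_s}=f,\qquad x_i\in\bbF_q[t].
\end{equation}
Given a multiple $e$ of $N$, put $e_i=e/k_i$. We call $f$ a \emph{strict sum} of powers with exponents $k_0,\ldots,k_s$ if (\ref{eq:waring}) has a solution with $\deg x_i\leq e_i$, where $e$ is the least multiple of $N$ with $e\geq\deg f$. The degree bound plays the role of positivity over $\bbZ$. When all exponents equal $k$, the least number of summands that suffices for all $f$ of large degree is denoted $G_q(k)$.

\subsubsection{The singular series}
For $D\in\bbF_q[t]$ monic, write $|D|=q^{\deg D}$ and
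\[ \sigma(D)=|D|^{-s}\,\#\{\text{solutions of (\ref{eq:waring}) modulo }D\},\qquad \mathfrak{S}(f)=\prod_{\varpi\text{ prime}}\lim_{o\to\infty}\sigma(\varpi^o). \]
Suppose $\deg f\leq e$, and let $f_e$ be the coefficient of $t^e$ in $f$. For $\mathbf a\in\bbF_q^{s+1}$ with $\sum a_i^{k_i}=f_e$, let $r_e(f;\mathbf a)$ be the number of solutions of (\ref{eq:waring}) with
\[ x_i=a_it^{e_i}+\text{lower order terms}. \]
The Hardy--Littlewood heuristic predicts that $r_e(f;\mathbf a)$ is close to $\mathfrak S(f)\,q^{(\sum 1/k_i-1)e}$.

\subsection{The threshold problem}
There are only $q^{\sum(e_i+1)}$ tuples with $\deg x_i\leq e_i$. So if $\sum 1/k_i<1$, most polynomials of large degree $e$ are not strict sums. The heuristic suggests that this is the true threshold.

\begin{problem}
How large must $\sum 1/k_i$ be in order that every polynomial of large degree be a strict sum of powers with exponents $k_0,\ldots,k_s$? Is the critical value $1$?
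\end{problem}

Over $\bbZ$ the question goes back to Fre\u{\i}man and Scourfield \cite{scourfield}, and to Roth \cite{roth}, who showed that the first $50$ of the ascending exponents $2,3,4,\ldots$ suffice. Liu--Zhao \cite{liu-zhao} reduced this number to $13$. For general exponents, Br\"udern--Wooley \cite{bruedern-wooley} need a sum of reciprocals of size $2\log\min k_i+O(1)$. For equal exponents, Chow--Dietmann \cite{chow-dietmann} have recently shown that a large absolute constant is enough.

Over $\bbF_q[t]$, most work concerns equal exponents. Liu--Wooley \cite{liu-wooley} proved that $G_q(k)=O(k\log k)$. For $p$ and $q$ large, Sawin \cite{sawin} obtained the asymptotic formula with about $4k$ variables, and Hase-Liu \cite{hase-liu} with more than $2k$. Seven cubes were treated by Glas--Hochfilzer \cite{glas-hochfilzer}. All of these results have $\sum 1/k_i>2$. That is the limit of any method which bounds the minor arcs in absolute value, even with square-root cancellation in every exponential sum.

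\subsection{Results for mixed powers}
We show that in large characteristic the counting bound is correct up to two summands. In the following statement the exponents are in arbitrary order.

\begin{maintheorem}\label{thm:main}
Let $k_0,\ldots,k_s\geq 2$ satisfy
\begin{equation}\label{eq:hyp}
\frac1{k_1}+\cdots+\frac1{k_{s-1}}>1.
\end{equation}
There are constants $C,\delta>0$ and a non-zero $P\in\bbZ[X_0,\ldots,X_s]$, depending only on the exponents, such that the following hold whenever $p\geq C$.
\begin{enumerate}
\item Let $e\geq C$ be a multiple of $N$, let $\deg f\leq e$, and let $\mathbf a\in\bbF_q^{s+1}$ satisfy $\sum a_i^{k_i}=f_e$ and $P(\mathbf a)\neq0$. Then $\mathfrak S(f)\geq 1/2$ and
\[ \left|\frac{r_e(f;\mathbf a)}{q^{(\sum 1/k_i-1)e}}-\mathfrak S(f)\right|\leq q^{-\delta e}. \]
\item Every $f\in\bbF_q[t]$ of degree at least $C$ is a strict sum of powers with exponents $k_0,\ldots,k_s$.
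\end{enumerate}
\end{maintheorem}

The field is fixed while the degree grows, and it may be a prime field. Condition (\ref{eq:hyp}) can be arranged whenever $\sum 1/k_i>1+\epsilon$ and two of the exponents are at least $2/\epsilon$. In this sense the critical value is $1$. We record the two classical special cases.

\begin{maincorollary}\label{cor:special}
Let $k\geq2$, and suppose that $p$ is sufficiently large in terms of $k$.
\begin{enumerate}
\item We have $k\leq G_q(k)\leq k+3$.
\item The least $n$ such that every polynomial of large degree is a strict sum of powers with exponents $k,k+1,\ldots,k+n-1$ equals $(\exp(1)-1)k+O(1)$. For $k=2$ it lies between $3$ and $5$.
\end{enumerate}
\end{maincorollary}

The upper bounds come from Theorem~\ref{thm:main} and the lower bounds from the counting argument above.

\begin{remark}
Below the square-root barrier, some solutions have to be excluded from the asymptotic formula. For instance, take $k+3$ exponents equal to an odd number $k\geq5$, and $f=0$. The solutions whose terms cancel in pairs then outnumber the main term. The condition $P(\mathbf a)\neq0$ removes such families.
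\end{remark}

\begin{remark}
We do not prove that $\sum 1/k_i>1$ alone is sufficient. In particular, we do not reach the expected bound $G_q(k)\leq k+1$. We also say nothing about small characteristic, and we have not made $C$ explicit.
\end{remark}

\subsection{Obstacles and strategies}
Write $F=x_1^{k_1}+\cdots+x_s^{k_s}$. A mean value argument shows that $F(x)=g$ has the expected number of solutions for \emph{generic} $g$. The difficulty is to specialize $g$ to the thin family $f-x_0^{k_0}$. The varieties $F(x)=g$ are affine and very singular at infinity, so their cohomology jumps under specialization.

We write $f-g$ as a product of linear factors and let its roots come together in blocks of size $k_0$. Each time a block produces vanishing cycles, we lose one cohomological degree. At most points at infinity, however, a block can only produce vanishing cycles if all of $x_1,\ldots,x_s$ acquire a root near it. We show that each such common root costs codimension at least some $\gamma>1$. When many blocks are involved, the gain outweighs the loss. When few are involved, the mean value argument still applies. This accounts for the two extra summands: $x_0$ supplies the blocks, and $x_s$ makes $\gamma$ larger than $1$.

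\subsubsection{Relation to other methods}
The circle method was carried out at the level of complexes by Browning--Sawin \cite{browning-sawin}, and our bound for individual minor arcs adapts Sawin's tangent space argument \cite{sawin}. The use of adjoint divisors to bound families of non-free curves follows the approach to geometric Manin's conjecture in \cite{lehmann-tanimoto,lrt}. Combining information on weights with exponential Betti bounds to count points over a fixed field is familiar from Ellenberg--Venkatesh--Westerland \cite{evw}. We use it at the level of zeta functions, as in Bilu--Das--Howe \cite[\S7]{bdh}.

\subsection{Organization}
Notation and standard facts are collected in \S\ref{sec:recollections}. In \S\ref{sec:curves} we bound the dimensions of spaces of polynomial curves on the level sets of $F$, first over $\bbC$ and then, uniformly in the degree, in large characteristic. The major and minor arcs are estimated in \S\ref{sec:arcs}. The specialization argument occupies \S\ref{sec:vanishing}, and Theorem~\ref{thm:main} is deduced in \S\ref{sec:counting}.

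\section{Recollections}\label{sec:recollections}
Here we fix notation and state the facts about zeta functions, cones and perverse sheaves that are used later.

\subsection{Notation}
From now on we assume (\ref{eq:hyp}), which forces $s\geq4$. Put
\[ k=\max_{0\leq i\leq s}k_i,\qquad F=\sum_{i=1}^sX_i^{k_i},\qquad \kappa=\sum_{i=1}^s\frac1{k_i}-1. \]
Since $\kappa>1/k_s$, we can choose rational numbers $\theta_1,\ldots,\theta_s\in(0,1)$ and a real number $\gamma$ with
\begin{equation}\label{eq:theta}
\sum_{i=1}^s\frac{\theta_i}{k_i}=\kappa,\qquad 1<\gamma\leq\min\Big(2,\sum_{i=1}^s\theta_i\Big).
\end{equation}
Indeed, take $\theta_s$ close to $1$ and the other $\theta_i$ equal to each other. Then $\sum(1-\theta_i)/k_i=1$, and so for every $o\geq0$,
\begin{equation}\label{eq:convex}
\sum_{i=1}^s\max(1,o/k_i)\geq\sum_{i=1}^s\big(\theta_i+(1-\theta_i)o/k_i\big)\geq o+\gamma.
\end{equation}
Unless stated otherwise, constants depend only on the exponents.

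\subsection{Weights and total degree}
Say that a sequence $(\Delta_r)_{r\geq1}$ has \emph{total degree} at most $b$ if $\Delta_r=\sum_{z\in\bbC^\times}n_zz^r$ with $n_z\in\bbZ$ and $\sum|n_z|\leq b$. Bombieri \cite{bombieri} proved that if $Z\subset\bbA^n_{\bbF_q}$ is defined by $m$ equations of degree at most $k$, then $\#Z(\bbF_{q^r})$ has total degree at most $(4k+9)^{n+m}$.

\begin{lemma}\label{lem:amplify}
If $(\Delta_r)$ has total degree at most $b$ and $\Delta_r/\rho^r$ is bounded, then $|\Delta_1|\leq b\rho$.
\end{lemma}
\begin{proof}
The rational function $\sum_r\Delta_rT^r$ has a pole at $1/z$ whenever $n_z\neq0$, and it converges for $|T|<1/\rho$. Hence all these $z$ satisfy $|z|\leq\rho$.
\end{proof}

\subsection{Asymptotic cones}\label{subsec:cones}
Give the coordinates of an affine space positive integer weights. The \emph{asymptotic cone} of a subvariety $W$ is the zero set of the top-weight parts of the polynomials vanishing on $W$. It has the same dimension as $W$. If a polynomial of weight at most $m$ vanishes on $W$, then its part of weight $m$ vanishes on the cone.

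\subsection{Small complexes}\label{subsec:small}
We work with constructible $\overline{\bbQ}_\ell$-complexes on varieties over $\overline{\bbF}_q$. Recall that $\calK\in\pD^{\leq n}$ means $\dim\operatorname{supp}\mathcal H^i(\calK)\leq n-i$ for all $i$. A complex on an irreducible variety $Z$ will be called \emph{$m$-small} if it lies in $\pD^{\leq\dim Z-m}$. In that case $H^i_c(Z,\calK)=0$ for $i>2\dim Z-m$. We need the following facts.
\begin{enumerate}
\item The category $\pD^{\leq n}$ is stable under extensions and quasi-finite pullback. If $\calK\in\pD^{\leq n}$ and the fibers of $\phi$ meet its support in dimension at most $m$, then $R\phi_!\calK\in\pD^{\leq n+m}$ \cite[4.2.4]{bbd}.
\item The Fourier transform is perverse $t$-exact \cite[1.3.2]{laumon}.
\item For a function $\tau$, the unshifted nearby and vanishing cycles fit in a triangle $\calK|_{\tau=0}\to\Psi_\tau\calK\to\Phi_\tau\calK$. Both functors commute with proper pushforward and smooth pullback, and both send $\pD^{\leq n}$ to $\pD^{\leq n-1}$ \cite[\S4]{illusie}. If $\tau$ is the second coordinate on $Z\times\bbA^1$, then $\Phi_\tau$ kills every complex pulled back from $Z$.
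\end{enumerate}

\section{Polynomial curves on the level sets of $F$}\label{sec:curves}
This section studies the cone that will appear at infinity in \S\ref{sec:vanishing}. The outcome is Theorem~\ref{thm:dimension}. We first treat curves over $\bbC$, where the minimal model program is available. The resulting bounds transfer to large characteristic for curves of bounded degree, and a degeneration then reduces arbitrary degree to bounded degree.

\subsection{Statement}
Let $K$ be an algebraically closed field, and let $a\in K^s$ satisfy $NF(a)a_1\cdots a_s\neq0$. For $e$ divisible by $N$, put
\[ Y_e(a)=\{y\in K[u]^s:\ \deg y_i\leq e_i,\ y(0)=a,\ F(y)=F(a)\}. \]
For $y\in Y_e(a)$, write $j_i(y)=e_i-\deg y_i$ and $o(y)=\min_i(k_i-1)j_i(y)$. The gradient of $F$ defines a map of bundles on $\bbP^1$,
\[ dF_y:\bigoplus_{i=1}^s\calO(e_i)\longrightarrow\calO(e), \]
whose image is $\calO(e)(-o(y)\cdot\infty)$. Let $E_y$ be its kernel. The tangent space to $Y_e(a)$ at $y$ is $H^0(E_y(-1))$. We call $y$ \emph{$m$-free} if every line bundle summand of $E_y$ has degree at least $m$.

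\begin{theorem}\label{thm:dimension}
There is an $\eta>0$ with the following property. For every $\epsilon>0$ there is a non-zero $P_\epsilon\in\bbZ[X_1,\ldots,X_s]$, divisible by $NFX_1\cdots X_s$, such that if $P_\epsilon(a)\neq0$ and $e$ is large in terms of $\epsilon$, then:
\begin{enumerate}
\item for each integer $J\geq0$, the locus in $Y_e(a)$ where all $j_i\geq J$ has dimension at most $\kappa e-\gamma J+\epsilon e$;
\item the locus of $y\in Y_e(a)$ that are not $\eta e$-free has dimension at most $\kappa e-\eta e$.
\end{enumerate}
\end{theorem}

\subsection{Subvarieties through a generic point}
Let $X\subset\bbA^s_\bbC$ be the smooth hypersurface $F=1$. Let $Z\subset X$ be an irreducible closed subvariety of positive dimension that contains a point of $X$ generic over $\overline\bbQ$. Choose a resolution $\tZ$ of the closure of $Z$ in $(\bbP^1)^s$, and let $A_i$ be the polar divisor of $x_i$ on $\tZ$. We may assume that the support $D$ of $\sum A_i$ has simple normal crossings. Let $B_i\sim A_i$ be the divisor $x_i=c_i$ for a general constant $c_i$, and put
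\[ \Delta=D+\sum\theta_iB_i. \]

\begin{lemma}\label{lem:big}
The divisor $K_{\tZ}+\Delta$ is $\bbQ$-linearly equivalent to an effective divisor. If $Z\neq X$, it is big.
\end{lemma}

The last step of the proof combines the conormal sequence with a vanishing theorem, in the spirit of Beheshti--Starr \cite{beheshti-starr}.

\begin{proof}
\emph{Step 1: an effective divisor.} Spread $(\tZ,D,x)$ out to a smooth projective family $(\calZ,\mathcal D,x)$ over a $\overline\bbQ$-variety, with $\tZ$ the fiber over a generic complex point. The map $\calZ\setminus\mathcal D\to X$ is dominant, because its image contains a generic point. It is therefore smooth at the generic point of $\tZ$. After extending scalars to $\bbC$ and cutting down the base, we may assume that it is \'etale there. The base then has dimension $\dim X-\dim Z$.

The variety $X$ carries the nowhere vanishing form $\Omega=\pm(\partial_lF)^{-1}\bigwedge_{i\neq l}dx_i$. Its pullback restricts to a non-zero rational section of $\omega_\calZ(\mathcal D)|_{\tZ}\cong\calO(K_{\tZ}+D)$. Put
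\[ R=\operatorname{div}(\Omega)+\sum\theta_iA_i\sim_\bbQ K_{\tZ}+\Delta. \]
Let $\Gamma\subset\tZ$ be a prime divisor. If $\Gamma\not\subset D$, its coefficient in $R$ is non-negative, and it is zero exactly when the map to $X$ is \'etale at the generic point of $\Gamma$.

Suppose instead that $\Gamma\subset D$, with local equation $z$ on $\calZ$. Let $m_i$ be its multiplicity in $A_i$, and choose $l$ so that $h=k_lm_l$ is maximal. The $z^{m_i}dx_i$ are regular logarithmic forms, and $\Omega$ is a unit times $z^{h-\sum m_i}\bigwedge_{i\neq l}z^{m_i}dx_i$. By (\ref{eq:theta}), the coefficient of $\Gamma$ in $R$ is
\[ \sum_i\frac{1-\theta_i}{k_i}(h-k_im_i)+\operatorname{ord}_\Gamma\Big(\bigwedge_{i\neq l}z^{m_i}dx_i\Big)\geq0. \]
It is zero only if all the $k_im_i$ are equal and the $z^{m_i}dx_i$ generate $\Omega^1_\calZ(\log\mathcal D)$ at the generic point of $\Gamma$. In particular $R\geq0$.

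Now assume $Z\neq X$. The differential of a local coordinate on the base restricts along $\tZ$ to a form $\sum\omega_idx_i$. Here $\omega\in\bbC(Z)^s$ is well defined and non-zero modulo the gradient of $F$. By the above, at the generic point of every prime divisor not contained in $R$, the class $\omega$ has a representative in $\bigoplus\calO(-A_i)$.

\emph{Step 2: a minimal model.} Suppose that $R$ is not big. For small rational $\epsilon>0$, the boundary $\Delta+\epsilon\sum(B_i-A_i)\sim_\bbQ\Delta$ is big and klt. By \cite[Corollaries 1.4.2 and 3.9.2]{bchm}, a $(K_{\tZ}+\Delta)$-MMP ends with a birational contraction $\tZ\dashrightarrow Z'$ such that $(Z',\Delta')$ is $\bbQ$-factorial and log canonical and $R'$ is semiample. Primes denote pushforwards. A general fiber of the fibration defined by $R'$ has positive dimension, and it is disjoint from $R'$ because $R'$ is effective.

Let $S$ be this fiber if it is a curve, and a general complete intersection surface in it otherwise. Then $S$ is normal, and it meets any given subset of codimension two in codimension at least two. We write $A_i,B_i,D$ for the restrictions to $S$ of $A'_i,B'_i,D'$. By Step 1, the divisor $H=k_iA_i$ on $S$ does not depend on $i$. It is big, because $\sum A_i'$ is big. If $S$ is a curve, we get the contradiction
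\[ 0=\deg\Big(K_S+D+\sum\theta_iB_i\Big)\geq-2+1+\gamma>0. \]

\emph{Step 3: the surface case.} At a point of a log canonical surface pair, the coefficients of the $\bbQ$-Cartier boundary divisors through that point sum to at most $2$ \cite[Theorem 18.22]{kollar}. Since $1+\sum\theta_i>2$, every point of $D$ misses some $B_i$. Near such a point $x_i-c_i$ generates $\calO(A_i)$, and hence so does $x_i$. It follows that $H$ is Cartier, and that $\calO(H)$ is generated by the sections $1,x_1^{k_1},\ldots,x_s^{k_s}$. It also follows that the sequence
\[ 0\longrightarrow\calO_S(-H)\xrightarrow{\ (k_ix_i^{k_i-1})\ }\bigoplus_i\calO_S(-A_i)\longrightarrow\mathcal Q\longrightarrow0 \]
defining $\mathcal Q$ is locally split along $D$. It is locally split elsewhere because $F(x)=1$. Thus $\mathcal Q$ is reflexive, and $\omega$ extends to a non-zero global section of $\mathcal Q$. But $H^0(\calO_S(-A_i))=0$. Moreover $H^1(\calO_S(-H))=0$ by Mumford's vanishing theorem for big semiample divisors on normal surfaces \cite{mumford}. This is a contradiction.
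\end{proof}

\begin{proposition}\label{prop:complex}
There is a constant $c\in(0,1)$ with the following property. Let $a\in\bbC^s$ have algebraically independent coordinates. Let $W$ be a variety of maps $y:\bbA^1\to\{F=F(a)\}$ with $y(0)=a$ and $\deg y_i\leq d_i$. Then
\[ \dim W\leq\sum\theta_id_i+s. \]
If all these maps land in a proper closed subset, then $\dim W\leq(1-c)\sum\theta_id_i+s$.
\end{proposition}
\begin{proof}
After rescaling, $a$ is a point of $X$ generic over $\overline\bbQ$. We may assume that $W$ is irreducible of positive dimension. Let $Z$ be the closure of the union of the curves. A general $y\in W$ lifts to a map $C=\bbP^1\to\tZ$ that meets $D$ only at $\infty$. The tangent space of $W$ injects into the space of sections of $T_{\tZ}(-\log D)|_C$. Together with $u\,\partial_u$, these sections generate the bundle generically. So it has no $H^1$, and
\[ \dim W\leq-(K_{\tZ}+D)\cdot C+s=\sum\theta_i\deg y_i-R\cdot C+s. \]
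The curves $C$ cover $\tZ$, so $R\cdot C\geq0$.

If $Z\neq X$, then $R$ is big by Lemma~\ref{lem:big}. By \cite[Theorem 1.3]{hmx}, the system $|\lfloor m(K_{\tZ}+\Delta)\rfloor|$ is birational for some $m$ depending only on $s$ and the $\theta_i$. For a nef and big Cartier divisor $M$ on a smooth projective variety of dimension less than $s$, the divisor $K+sM$ is pseudo-effective, by Kawamata--Viehweg vanishing. Applying this to the moving part of our system on a resolution, we see that $K_{\tZ}+smR$ is pseudo-effective. Hence
\[ (1+sm)\,R\cdot C\geq\Delta\cdot C\geq\sum\theta_i\deg y_i, \]
and we take $c=1/(1+sm)$.
\end{proof}

\subsection{Curves of bounded degree}
Fix an integer $m\geq0$ and put $c'=c\kappa/2$. For $L$ a large multiple of $N$, write $L_i=L/k_i$. For $y\in Y_L(a)$, let $\rho(y)$ be the corank of
\begin{equation}\label{eq:corank}
dF_y:\bigoplus H^0(\calO(L_i-m-2))\longrightarrow H^0(\calO(L-m-2)).
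\end{equation}

\begin{lemma}\label{lem:bounded}
For every $L$ that is large in terms of $m$, there is a non-zero $P\in\bbZ[X_1,\ldots,X_s]$ such that, over any algebraically closed field, $P(a)\neq0$ implies for all integers $j\geq0$ that
\begin{align*}
\dim\{y\in Y_L(a): j_i(y)\geq j\text{ for all }i\}&\leq\kappa L-\gamma j+s,\\
\dim\{y\in Y_L(a):\rho(y)\geq j\}&\leq\kappa L-c'j+s.
\end{align*}
\end{lemma}
\begin{proof}
Both sets are empty for $j>L$. So the inequalities define a constructible subset of $\bbA^s_\bbZ$, and it is enough to prove them for $a$ as in Proposition~\ref{prop:complex}. The first one follows directly from that proposition.

For the second, suppose first that $y$ is $(m+1)$-free. Then $H^1(E_y(-m-2))=0$, so $\rho(y)\leq o(y)$. Thus $\rho(y)\geq j$ implies $k_i\deg y_i\leq L-j$ for all $i$. Such $y$ form a set of dimension at most $\kappa(L-j)+s$.

Now let $W$ be an irreducible family of curves that are not $(m+1)$-free, and write $X$ for the level set containing them. Evaluation at $m+1$ points is nowhere submersive on $W$, so it is not dominant. Let $n\leq m$ be maximal such that the graph evaluation $W\times(\bbA^1)^n\to(\bbA^1\times X)^n$ is dominant. A component $W'$ of a general fiber has dimension at least $\dim W-ms$, and the graphs of its members are not dense in $\bbA^1\times X$. They therefore satisfy an equation $\sum_ru^rG_r(y(u))=0$ with $G_0\neq0$ on $X$.

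Give the coefficient of $u^r$ in $y_i$ weight $r$. The asymptotic cone of $W'$ lies in $Y_L(a)$, and its members satisfy $G_0(y(u))=0$. By Proposition~\ref{prop:complex},
\[ \dim W\leq(1-c)\kappa L+(m+1)s\leq\kappa L-c'L \]
once $L$ is large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dimension}}
Take $m,L,P$ as in Lemma~\ref{lem:bounded}, with $P$ divisible by $NFX_1\cdots X_s$, and suppose $P(a)\neq0$. We will use different values of $m$ and $L$ for the two assertions, and let $P_\epsilon$ be the product of the two resulting polynomials.

Let $W\subset Y_e(a)$ be irreducible and locally closed, and put $n=\lceil e/L\rceil$. Pick a member of $W$, and distinct points $u_1,\ldots,u_n$ at which its values $a^{(1)},\ldots,a^{(n)}$ satisfy $P\neq0$. Let $W'\subset W$ be the locus of curves taking these values, so that $\dim W'\geq\dim W-sn$.

Put $\varphi=\prod(u-u_h)$, and expand each $x\in W'$ in base $\varphi$:
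\[ x_i=\sum_{r=0}^{L_i}x_{i,r}\varphi^r,\qquad\deg x_{i,r}<n. \]
The digits $x_{i,0}$ are fixed. Give the coefficients of $x_{i,r}$ weight $r$, and identify $x$ with the $n$-tuple of curves
\[ y^{(h)}_i(v)=\sum_rx_{i,r}(u_h)v^r,\qquad h=1,\ldots,n. \]
When expansions are multiplied, a carry moves a term to a higher digit without changing its weight. So the $r$th digit of $F(x)$ has weight at most $r$. Its part of weight $r$, evaluated at $u_h$, is the coefficient of $v^r$ in $F(y^{(h)})$. Hence the asymptotic cone $W_0$ of $W'$ satisfies
\begin{equation}\label{eq:product}
W_0\subset\prod_{h=1}^nY_L(a^{(h)}),\qquad\dim W\leq\dim W_0+sn.
\end{equation}

For (1), take $m=0$ and suppose that all $j_i\geq J$ on $W$. Then $\deg x_i\leq n(L_i-\lfloor J/n\rfloor)$, so $j_i(y^{(h)})\geq\lfloor J/n\rfloor$ on $W_0$. Lemma~\ref{lem:bounded} and (\ref{eq:product}) give
\[ \dim W\leq\kappa e-\gamma J+\kappa L+(2s+2)n. \]
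This proves (1) if $L$, and then $e$, are large in terms of $\epsilon$.

For (2), fix $m\geq16s/c'$ and a corresponding $L$. Suppose that no member of $W$ is $\frac{me}{4L}$-free. For $x\in W'$, consider the linear map given by $dF_x$,
\[ \bigoplus_i\{\xi\in\varphi K[u]:\deg\xi<n(L_i-m)\}\longrightarrow\{\xi\in\varphi K[u]:\deg\xi<n(L-m)\}. \]
Its cokernel contains $H^1(E'(-n(m+1)-1))$, where $E'$ is the kernel of $dF_x$ on $\bigoplus\calO(nL_i)$. Since $E_x\subset E'\subset E_x(L\cdot\infty)$, the bundle $E'$ has a quotient line bundle of degree less than $mn/4+L$. So the corank is at least $mn/2$ when $e$ is large.

The matrix entries of this map from digit $r$ to digit $r'$ have weight at most $r'-r$. Their parts of weight exactly $r'-r$ form the direct sum of the maps (\ref{eq:corank}) for the curves $y^{(h)}$. Applying \S\ref{subsec:cones} to the minors, we find that $\sum_h\rho(y^{(h)})\geq mn/2$ on $W_0$. Lemma~\ref{lem:bounded} and (\ref{eq:product}) now give, for large $e$,
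\[ \dim W\leq\kappa e+\kappa L+2sn-\frac{c'mn}2\leq\kappa e-\frac{c'm}{4L}\,e. \]
We take $\eta=\min(1,c')\,m/(4L)$. \qed

\section{Major and minor arcs}\label{sec:arcs}
We now set up the circle method for the equation $F(x)=g$, with $g$ varying. The goal is Proposition~\ref{prop:mean}, a cohomological mean value estimate over residue classes of $g$.

\subsection{Parameters}\label{subsec:parameters}
With $\eta$ as in Theorem~\ref{thm:dimension}, put
\begin{gather*}
M=k+\Big\lceil\frac{2k+3}\kappa\Big\rceil,\qquad\beta=\min\Big(\frac\eta k,\frac1{4kM}\Big),\qquad\epsilon=\frac{(\gamma-1)\beta}{10},\\
J=\lfloor\beta e\rfloor,\qquad J_1=MJ,\qquad\mu=\Big\lfloor\frac{(\gamma-1)J}4\Big\rfloor.
\end{gather*}
We assume that $p>k$, and that $p$ and $e$ are large enough for Theorem~\ref{thm:dimension} to apply and for
\begin{equation}\label{eq:large}
1\leq2\epsilon e\leq\mu,\qquad(1+\kappa)k(e/p+1)\leq J.
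\end{equation}
The lower bound on $p$ does not depend on $e$. Note also that $kJ\leq\eta e$ and $kJ\leq J_1\leq e/(4k)$. In Theorem~\ref{thm:main} we take $P=X_0P_\epsilon$. We fix $f$ and $\mathbf a=(a_0,a)$ as in part (1) of that theorem.

\subsection{The circle method for complexes}
Let $\bX$ be the affine space of tuples $(x_1,\ldots,x_s)$ with $x_i=a_it^{e_i}+\cdots$, so that $\dim\bX=(1+\kappa)e$. Let $\bF$ be the affine space of polynomials with leading term $g_0=F(a)t^e$, and let $\pi:\bX\to\bF$ be the map given by $F$.

Let $V$ be the dual of the space $H^0(\calO(e-1))$ of polynomials of degree less than $e$. We say that $\alpha\in V$ \emph{factors through} an effective divisor $Q$ on $\bbP^1$ if it kills the sections vanishing on $Q$. Let $\deg\alpha$ be the least degree of such a $Q$. If $\deg\alpha\leq e/2$, the minimal $Q$ is unique, and we call it the \emph{denominator} of $\alpha$. Define closed subsets
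\[ V_1=\{\deg\alpha\leq J_1\},\qquad\Sigma=\{\alpha\in V_1:\text{the denominator has fewer than $J$ distinct points}\}. \]

Fix a non-trivial additive character $\psi$. For a locally closed subset $U\subset V$, let $\calR_U$ be the compactly supported pushforward, from $U\times\bX\times\bF$ to $\bF$, of
\[ \calL_\psi\big(\alpha(F(x)-g)\big)[2\dim\bX](\dim\bX). \]
By orthogonality, $\calR:=\calR_V$ equals $R\pi_!\overline\bbQ_\ell[2\kappa e](\kappa e)$. Putting $\calE=\calR_{V\setminus\Sigma}$, we have a triangle
\begin{equation}\label{eq:triangle}
\calE\longrightarrow\calR\longrightarrow\calR_\Sigma.
\end{equation}

\begin{proposition}\label{prop:mean}
Let $D$ be a monic polynomial of degree at most $2kJ$. Then the restriction of $\calE$ to any residue class modulo $D$ in $\bF$ is $2J$-small.
\end{proposition}

For $0\leq i\leq s$ and $\alpha\in V$, write
\[ \calK_{i,\alpha}=R\Gamma_c\big(\bbA^{e_i},\calL_\psi(\alpha(x_i^{k_i}-a_i^{k_i}t^e))\big)[2e_i], \]
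where $x_i=a_it^{e_i}+\cdots$. The products $\calK_\alpha=\bigotimes_{i=1}^s\calK_{i,\alpha}$ are the stalks of a complex $\calK$ on $V$. We estimate them in the next two lemmas.

\subsection{Major arcs}
Put $\nu_i(1)=1$, and $\nu_i(o)=2\max(1,o/k_i)$ for $o\geq2$. By (\ref{eq:convex}) and the fact that $s\geq4$,
\begin{equation}\label{eq:nu}
\sum_{i=1}^s\nu_i(o)\geq2o+2\qquad(o\geq1).
\end{equation}

\begin{lemma}\label{lem:major}
Let $\alpha\in V_1$ have denominator $Q$. If $\infty\in Q$, then $\calK_{i,\alpha}=0$. Otherwise $\calK_{i,\alpha}$ lies in degrees at most $-\sum_b\nu_i(o_b)$, where the $o_b$ are the multiplicities of $Q$.
\end{lemma}
\begin{proof}
Since $\deg Q\leq e_i$, the jets of $x_i$ along $Q$ are independent coordinates. So $\calK_{i,\alpha}$ is a tensor product of local complexes. At $\infty$, the subleading coefficients of $x_i^{k_i}$ are obtained from those of $x_i$ by a triangular automorphism, so the local complex vanishes.

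At a finite point with parameter $z$ and multiplicity $o$, the phase is $\operatorname{res}(rx^{k_i}z^{-o})$ for a unit $r$. For $o=1$ this gives a Gauss sum, which lies in normalized degree $-1$. For $o\geq2$ the units $x$ contribute nothing, because there the phase is a non-constant linear function of the last coefficient. Substituting $x=zx'$ then lowers the normalized degree by $2$ and replaces $o$ by $o-k_i$. The bound follows by induction.
\end{proof}

\subsection{Minor arcs}

\begin{lemma}\label{lem:minor}
The set $V\setminus V_1$ has a finite stratification such that, on each stratum $U$, the complex $\calK$ lies in degrees at most $-\dim U-(2k+2)J$.
\end{lemma}
\begin{proof}
Let $h_i$ be the dimension of the critical locus of the form $x\mapsto\alpha(x^{k_i})$ on polynomials of degree less than $e_i$. This form is the part of degree $k_i$ of the phase defining $\calK_{i,\alpha}$. It is non-singular on a general linear subspace of codimension $h_i$. On each translate of that subspace the cohomology lies in the middle degree, by Deligne \cite[8.5]{deligne1}. Hence $\calK_{i,\alpha}$ lies in degrees at most $-c_i$, where $c_i=e_i-h_i$.

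We claim that if $h_i\geq1$, then $\alpha$ factors through $(k_i-1)Q$ for some $Q$ of degree at most $c_i+e/p+1$. This is a variant of the argument in \cite{sawin}. Put $n=e_i-1$, and restrict $\alpha$ to $H^0(\calO(k_in))$, the space of sections vanishing on $(k_i-1)\infty$. Let $x$ be the generic point of a component of dimension $h_i$ of the critical locus. Choose a coordinate $z$ on $\bbP^1$ in which $x$ has degree exactly $n$. Write $\alpha(G)$ as the coefficient of $z^{-1}$ in $\vartheta G$, with $\vartheta\in z^{-1}\overline\bbF_q[[z^{-1}]]$. Criticality says that $\vartheta x^{k_i-1}=r+O(z^{-n-2})$ for a polynomial $r$. In other words,
\[ \phi:=r/x^{k_i-1}=\vartheta+O(z^{-k_in-2}). \]
Let $\partial$ be a derivation over $\overline\bbF_q$ of the field generated by the coefficients and roots of $x$. Then $x^{k_i}\partial\phi$ is a polynomial of size $O(z^{-2})$, so $\partial\phi=0$. It follows that $\partial$ kills every pole of $\phi$ whose order is prime to $p$.

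Let $x_*$ be the largest factor of $x$ supported on the poles of $\phi$. At most $e/p$ poles have order divisible by $p$, and at most $n-\deg x_*$ roots of $x$ are not poles. The space of derivations has dimension at least $h_i$, so
\[ h_i\leq1+(n-\deg x_*)+e/p. \]
The restriction of $\alpha$ kills the multiples of $x_*^{k_i-1}$. So $Q=\operatorname{div}(x_*)+\infty$ proves the claim.

Stratify so that the $h_i$ are constant. On a stratum $U$, put $m=\min_{1\leq i\leq s}k_ic_i$ and $m'=m+k(e/p+1)$. Then $\dim U\leq m'$ and $J_1<\deg\alpha\leq m'$. This follows from the claim, or is trivial if $m=e$. On the other hand, $\sum c_i\geq(1+\kappa)m$. By (\ref{eq:large}),
\[ \sum c_i-\dim U\geq\kappa m'-(1+\kappa)k(e/p+1)\geq\kappa J_1-J\geq(2k+2)J.\qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mean}]
Let $\Lambda$ be the space of multiples of $D$ of degree less than $e$, and let $r:V\to\Lambda^\vee$ be the restriction map. Suppose that $\calK|_U$ lies in degrees at most $-\nu$, and that $r|_U$ has fibers of dimension at most $n$. On a coset of $\Lambda$, the complex $\calR_U[\dim\Lambda]$ is the Fourier transform of $Rr_!(\calK|_U\otimes\calL)$ for a rank one local system $\calL$. By \S\ref{subsec:small}, $\calR_U$ is therefore $(\nu-\dim U-n)$-small on that coset.

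For the strata of Lemma~\ref{lem:minor}, we can take $n=\deg D\leq2kJ$.

On $V_1\setminus\Sigma$ we may discard the denominators containing $\infty$, by Lemma~\ref{lem:major}. The remaining $\alpha$ correspond to proper fractions with denominator of degree at most $J_1$. Stratify them by their pole orders at the roots of $D$ and by the multiset of their other pole orders. Since $2J_1+\deg D\leq e$, two fractions with the same image under $r$ have the same polar parts away from $D$. Thus a pole of order $o$ contributes at most $2o$ to $\dim U+n$ if it is a root of $D$, and at most $o+1\leq2o$ otherwise. By (\ref{eq:nu}), it contributes at least $2o+2$ to $\nu$. There are at least $J$ poles, which gives the result.
\end{proof}

\section{Specialization to $f-x_0^{k_0}$}\label{sec:vanishing}
In this section we pass from the large families of Proposition~\ref{prop:mean} to the family $g=f-x_0^{k_0}$, by means of iterated vanishing cycles.

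\subsection{Statement}
Put $d=e/k_0$. Give $\bbA^e$ coordinates $z_{b,l}$, with $1\leq b\leq d$ and $1\leq l\leq k_0$. Those with a given $b$ form the $b$th \emph{block}. We map $\bbA^e$ to $\bF$ by
\[ g=f-a_0^{k_0}\prod_{b,l}(t-z_{b,l}), \]
and use the same notation for a complex and its pullback. As new coordinates we take $z_b=z_{b,1}$ and $\tau_{b,l}=z_{b,l}-z_b$ for $l\geq2$. On the subspace $T\cong\bbA^d$ where all $\tau_{b,l}$ vanish, we have $g=f-x_0^{k_0}$ with $x_0=a_0\prod(t-z_b)$.

Let $B\subset\bbA^e$ be the open set where the $z_b$ take at least $d-\mu$ distinct values, and put $T^\circ=T\cap B$.

\begin{theorem}\label{thm:small}
The restriction of $\calE$ to $T^\circ$ is $\mu$-small.
\end{theorem}

\subsection{Words in nearby and vanishing cycles}\label{subsec:words}
A \emph{word} $w$ is a sequence of letters $\Psi_\tau$ or $\Phi_\tau$, indexed by distinct variables $\tau=\tau_{b,l}$. Let $|w|$ be the number of letters $\Phi$. Let $B_w\subset B$ be the locus where the variables $\tau$ not occurring in $w$ vanish. Given a complex $\mathcal G$ on a variety over $\bF$, define $w(\mathcal G)$ by first pulling back along $B_w\to\bF$ and then applying the letters of $w$ from right to left. The result lives over $T^\circ$. For any variable $\tau$ not in $w$ there is a triangle
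\begin{equation}\label{eq:step}
w(\mathcal G)\longrightarrow w\Psi_\tau(\mathcal G)\longrightarrow w\Phi_\tau(\mathcal G).
\end{equation}

Order the variables block by block. We grow a binary tree, starting from the empty word and the first variable. The children of $w$ are $w\Psi_\tau$ and $w\Phi_\tau$. Here $\tau$ is the next variable if $w$ ends in a $\Psi$, and the first variable of the next block if $w$ ends in a $\Phi$. We stop when $|w|=J+\mu$, in which case we call $w$ \emph{full}, or when no variable is left. The leaves have the following properties.
\begin{itemize}
\item The letters $\Phi$ of a leaf belong to distinct blocks, which we call \emph{marked}.
\item A leaf that is not full contains every variable of every unmarked block.
\item By (\ref{eq:step}), $\calE|_{T^\circ}$ is an iterated extension of the complexes $w(\calE)[-|w|]$, where $w$ runs over the leaves.
\end{itemize}

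\subsection{Complexes depending on few points}
Let $S$ be a variety, and let $Q\subset\bbP^1\times S$ be a relative effective divisor of degree at most $J_1$ whose fibers have fewer than $J$ distinct points. We call a complex on $S\times\bF$ \emph{local} if, for some such $Q$, it is pulled back along
\[ (\sigma,g)\longmapsto\big(\sigma,\ (g-g_0)|_{Q_\sigma}\big) \]
from the vector bundle on $S$ with fibers $H^0(Q_\sigma,\calO(e-1))$.

\begin{lemma}\label{lem:local}
If $\mathcal G$ is local and $w$ is full, then $w(\mathcal G)=0$.
\end{lemma}
\begin{proof}
Fix a point $(\sigma,z)\in S\times T^\circ$. On the $J+\mu$ marked blocks, $z_b$ takes at least $J$ distinct values. So there is a marked block $b_0$ with $z_{b_0}\notin Q_\sigma$. Since $d-\mu-J\geq J_1$, we can choose a set $I$ of $\deg Q$ further blocks whose points $z_b$ are distinct and lie outside $Q_\sigma$. Put
\[ \Pi=\prod_{b\in I\cup\{b_0\}}\ \prod_l(t-z_{b,l}),\qquad n=\deg\Pi. \]
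Consider $(\Pi-t^n)|_Q$, which takes values in a vector bundle of rank $|I|$ on $S$. At our point, its derivatives with respect to the $z_b$ for $b\in I$ are $-k_0\Pi/(t-z_b)$. These form a basis of $H^0(Q_\sigma,\calO(n-1))$. Indeed, $\Pi$ is invertible along $Q_\sigma$, and no non-zero section of $\calO(|I|-1)$ vanishes on $Q_\sigma$.

So, \'etale locally, we can replace the coordinates $(z_b)_{b\in I}$ by $(\Pi-t^n)|_Q$, without changing $\sigma$, the other $z_b$, or any $\tau_{b,l}$. In the new coordinates, $(g-g_0)|_Q$ does not depend on the variables $\tau_{b_0,l}$. Thus $\mathcal G$ is constant in these variables. This property is preserved by restriction and by the letters of $w$ indexed by other variables. The letter $\Phi$ in the block $b_0$ therefore gives zero.
\end{proof}

\begin{lemma}\label{lem:sigma}
If $w$ is full, then $w(\calR_\Sigma)=0$.
\end{lemma}
\begin{proof}
Stratify $\Sigma$ by the sets $\Sigma_m$ where $\deg\alpha=m$. Let $S\subset\bbP^m$ be the closed set of divisors of degree $m$ with fewer than $J$ distinct points. The variety of pairs $(Q,\alpha)\in S\times\Sigma_m$ such that $\alpha$ factors through $Q$ maps properly and bijectively to $\Sigma_m$. By pushing forward first to $S\times\bF$, we express $\calR_{\Sigma_m}$ as the proper pushforward of a local complex. Now apply Lemma~\ref{lem:local}.
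\end{proof}

\subsection{The structure at infinity}
For $g\in\bF$ write $g_\lambda(t)=\lambda^eg(t/\lambda)$, and put
\[ \calX=\{(x,\lambda,g)\in\bX\times\bbA^1\times\bF: F(x)=g_\lambda\}. \]
Give $\lambda$ weight $1$ and the coefficient of $t^{e_i-r}$ in $x_i$ weight $r$. Then $\calX$ is a family of cones over $\bF$. Its locus $\lambda=0$ is $Y\times\bF$, where $Y=\pi^{-1}(g_0)$. The substitution $u=1/t$ identifies $Y$ with $Y_e(a)$, and $j_i(y)$ becomes the order of $y_i$ at $t=0$.

Call $y\in Y$ \emph{good} if it is $\eta e$-free and $j_l(y)<J$ for some $l$. Let $Y_{\mathrm{bad}}$ be the set of the remaining points. Since $\gamma J\leq\eta e$, Theorem~\ref{thm:dimension} gives
\begin{equation}\label{eq:bad}
\dim Y\leq\kappa e+\epsilon e,\qquad\dim Y_{\mathrm{bad}}\leq\kappa e-\gamma J+\epsilon e.
\end{equation}
Let $\calJ$ be the extension by zero to $\calX$ of the constant sheaf on $\lambda\neq0$.

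\begin{lemma}\label{lem:model}
If $w$ is full and $y$ is good, then $w(\calJ)$ vanishes on a neighborhood of $\{(y,0)\}\times T^\circ$.
\end{lemma}
\begin{proof}
Choose $l$ with $j:=j_l(y)<J$, and put $m=k_lj$. \'Etale locally near $y$, we can factor $x_l=A\chi_l$, where $A$ is monic of degree $j$ and specializes to $t^j$. For $i\neq l$, write $x_i=\xi_i+A^{k_l}\chi_i$ with $\deg\xi_i<m$. Division with remainder gives
\[ F(x)=F_0(A,\xi)+A^{k_l}G(x),\qquad\deg F_0<m, \]
where $F_0$ depends only on $A$ and $\xi=(\xi_i)_{i\neq l}$.

We claim that $x\mapsto(A,\xi,G)$ is smooth at $y$. A tangent vector fixing $A$ and $\xi$ is a tuple $v$ with $\deg v_i<e_i$, with $t^j\mid v_l$, and with $t^m\mid v_i$ for $i\neq l$. We must show that every multiple of $t^m$ of degree less than $e$ is of the form $dF_y(v)$. Since $m\leq\eta e$, we have $H^1(E_y(-1-m))=0$. Hence the tuples divisible by $t^m$ already give all multiples of $t^{m+o(y)}$. For $0\leq r<o(y)$, the vector $v_l=t^{j+r}$ gives a polynomial of order exactly $m+r$. It is allowed because $j+o(y)\leq m\leq e_l$. This proves the claim.

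The equation $F(x)=g_\lambda$ prescribes $G$ and imposes one congruence. So near $\{(y,0)\}\times\bF$, the variety $\calX$ is \'etale locally smooth over
\[ \calM=\{(A,\xi,\lambda,g):F_0(A,\xi)\equiv g_\lambda\bmod A^{k_l}\}, \]
compatibly with $\lambda$ and $g$. It is therefore enough to show that $w$ kills the sheaf $\calJ_\calM$ obtained by extension by zero from $\calM\cap\{\lambda\neq0\}$.

Let $S$ be the closure of the graph of the map $(A,\xi,\lambda)\mapsto[A(\lambda t)]\in\bbP^j$, defined for $\lambda\neq0$. It is proper over the space of triples $(A,\xi,\lambda)$, and isomorphic to it where $\lambda\neq0$. Let $Q\subset\bbP^1\times S$ be $k_l$ times the tautological divisor. It has degree $m\leq J_1$, and its fibers have at most $j<J$ points.

The linear map $h\mapsto\lambda^eh(t/\lambda)\bmod A^{k_l}$ kills the sections of $\calO(e-1)$ vanishing on $Q$. This is clear where $\lambda\neq0$, and follows on all of $S$ by density. Thus the equation of $\calM$, pulled back to $S\times\bF$, depends on $g$ only through $(g-g_0)|_Q$. So $\calJ_\calM$ is the proper pushforward of a local complex, and Lemma~\ref{lem:local} applies.
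\end{proof}

\begin{lemma}\label{lem:full}
If $w$ is full, then $w(\calR)$ is $(\gamma J-2\epsilon e)$-small.
\end{lemma}
\begin{proof}
Let $\overline\pi:\overline\calX\to\bF$ be the weighted projectivization of $\calX$. Let $\overline\calJ$ be the extension by zero of the constant sheaf on the open set $\lambda\neq0$, which is $\bX$. Up to a Tate twist, $\calR=R\overline\pi_*\overline\calJ[2\kappa e]$. The fibers of $\overline\pi$ have dimension at most $\dim Y$. Hence the pullback of $\overline\calJ$ to $B_w$ lies in $\pD^{\leq\dim B_w+\dim Y}$, and
\[ w(\overline\calJ)\in\pD^{\leq d+\dim Y}. \]

The vanishing in Lemma~\ref{lem:model} descends to $\overline\calX$. Indeed, $\overline\calX$ is covered by charts $H/\boldsymbol\mu_r$, where $H\subset\calX$ is obtained by setting a coordinate of weight $r$ equal to $1$. The action map $\mathbb G_m\times H\to\calX$ is a composite of an \'etale map and a universal homeomorphism, and it pulls $\calJ$ back to $\overline\bbQ_\ell\boxtimes\calJ|_H$. On the chart, $\overline\calJ$ is a direct summand of the finite pushforward of $\calJ|_H$.

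So, in each fiber over $T^\circ$, the support of $w(\overline\calJ)$ meets the ample divisor $\lambda=0$ inside the projectivization of $Y_{\mathrm{bad}}$. The fibers of the support thus have dimension at most $\dim Y_{\mathrm{bad}}$. Since $w$ commutes with $R\overline\pi_*$, we get
\[ w(\calR)\in\pD^{\leq d+\dim Y+\dim Y_{\mathrm{bad}}-2\kappa e}, \]
and we conclude by (\ref{eq:bad}).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:small}}
By \S\ref{subsec:words}, it is enough to show that $w(\calE)$ is $(J+2\mu)$-small for every leaf $w$.

If $w$ is full, then $w(\calE)=w(\calR)$ by (\ref{eq:triangle}) and Lemma~\ref{lem:sigma}. Lemma~\ref{lem:full} applies, and $\gamma J-2\epsilon e\geq J+3\mu$.

Suppose that $w$ is not full, and let $I$ be its set of marked blocks. On $B_w$, a certain number $l_b\geq1$ of the coordinates in each block $b\in I$ are equal to $z_b$, and all other coordinates are free. So $B_w$ maps quasi-finitely to
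\[ \Big\{\big((z_b)_{b\in I},g\big):g\equiv f\bmod\prod_{b\in I}(t-z_b)^{l_b}\Big\}, \]
which has the same dimension as $B_w$. The modulus has degree at most $2kJ$. By Proposition~\ref{prop:mean}, $\calE$ is $2J$-small on every fiber of this variety over $\bbA^I$. It is therefore $2J$-small on the whole variety, and hence on $B_w$. So $w(\calE)$ is $2J$-small, and $2J\geq J+2\mu$. \qed

\section{Counting representations}\label{sec:counting}
It remains to turn Theorem~\ref{thm:small} into an estimate over the fixed field $\bbF_q$, and to check that the main term is positive. We keep the notation of \S\ref{subsec:parameters}.

\subsection{The weight of the error term}
Let $\bX_0\cong\bbA^d$ be the space of polynomials $x_0=a_0t^d+\cdots$, mapped to $\bF$ by $x_0\mapsto f-x_0^{k_0}$.

\begin{proposition}\label{prop:vanishing}
We have $H^i_c(\bX_0,\calR_{V\setminus V_1})=0$ for $i>2d-\mu$.
\end{proposition}
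\begin{proof}
The stratum of $V_1$ on which the denominator has multiplicities $o_b$ has dimension at most $\sum(o_b+1)$. By Lemma~\ref{lem:major} and (\ref{eq:nu}), it follows that $\calR_\Sigma$ lies in degrees at most $0$. Including the factor $\calK_{0,\alpha}$ gains at least one more degree for each point of the denominator. Hence
\begin{equation}\label{eq:tail}
H^i_c(\bX_0,\calR_{V_1\setminus\Sigma})=0\qquad(i>2d-J).
\end{equation}

The fibers of $\pi$ have dimension at most $\dim Y$. So (\ref{eq:bad}), (\ref{eq:triangle}) and (\ref{eq:large}) show that $\calE$ lies in degrees at most $\mu$. The set $T\setminus T^\circ$ has dimension less than $d-\mu$. Together with Theorem~\ref{thm:small}, this gives $H^i_c(T,\calE)=0$ for $i>2d-\mu$. The same then holds for the direct summand $H^i_c(\bX_0,\calE)$. We conclude using (\ref{eq:tail}) and the triangle $\calR_{V\setminus V_1}\to\calE\to\calR_{V_1\setminus\Sigma}$.
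\end{proof}

\subsection{The singular series}
Define a multiplicative function $A$ by $\sigma(D)=\sum_{D'\mid D}A(D')$.

\begin{lemma}\label{lem:series}
Uniformly in $f$ and $q$, we have $\mathfrak S(f)=1+O(q^{-1/2})$ and
\[ \sum_{\deg D\leq J_1}A(D)=\mathfrak S(f)+O(q^{-\kappa J_1/6}). \]
\end{lemma}
\begin{proof}
By orthogonality, $A(\varpi^o)$ is a sum over the primitive additive characters modulo $\varpi^o$. Up to a root of unity, each term is a product of $s+1$ normalized complete sums. The recursion in the proof of Lemma~\ref{lem:major} bounds the $i$th of these by $k|\varpi|^{-\nu_i(o)/2}$. We have $\nu_i(o)\geq\max(1,2o/k_i)$. Together with (\ref{eq:nu}), this gives
\[ |A(\varpi^o)|\leq k^{s+1}|\varpi|^{-\max(3/2,\,\kappa o)}. \]
Thus $\mathfrak S(f)=\sum_DA(D)$ converges absolutely and equals $1+O(q^{-1/2})$. Moreover $\sum_D|A(D)|\,|D|^{\kappa/6}=O(1)$, which bounds the tail.
\end{proof}

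\subsection{Proof of Theorem~\ref{thm:main}}
For $\alpha\in V(\bbF_q)$, let $S(\alpha)$ be the average of $\psi(\alpha(x_0^{k_0}+F(x)-f))$ over $(\bX_0\times\bX)(\bbF_q)$. By orthogonality and Lemma~\ref{lem:major},
\[ \sum_{\alpha}S(\alpha)=\frac{r_e(f;\mathbf a)}{q^{(\sum1/k_i-1)e}},\qquad\sum_{\deg\alpha\leq J_1}S(\alpha)=\sum_{\deg D\leq J_1}A(D). \]
Let $\Delta_r$ be the difference of these two quantities, computed over $\bbF_{q^r}$ with the same $f$ and $\mathbf a$. By the trace formula, $q^{rd}\Delta_r$ is the trace of the $r$th power of Frobenius on $R\Gamma_c(\bX_0,\calR_{V\setminus V_1})$. The $i$th cohomology group of this complex has weights at most $i$ \cite[3.3.1]{deligne2}. By Proposition~\ref{prop:vanishing}, the sequence $\Delta_rq^{r\mu/2}$ is bounded.

We next bound its total degree. M\"obius inversion gives
\[ \sum_{\deg D\leq J_1}A(D)=\sum_{\deg D=J_1}\sigma(D)+(1-q)\sum_{\deg D<J_1}\sigma(D). \]
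For $m\leq J_1$, the sum of $\sigma(D)$ over $\deg D=m$ is $q^{m-d-\dim\bX}$ times the number of points of
\[ \{(x_0,x,D,H):x_0^{k_0}+F(x)-f=DH,\ D\text{ monic of degree }m,\ \deg H<e-m\}. \]
These varieties, and the one counted by $r_e(f;\mathbf a)$, are defined by $e$ equations of degree at most $k$ in $O(e)$ variables. The same identities hold over every $\bbF_{q^r}$. By Bombieri's bound, $(\Delta_r)$ has total degree at most $C_1^e$, with $C_1$ depending only on the exponents. Lemma~\ref{lem:amplify} gives
\[ |\Delta_1|\leq C_1^e\,q^{-\mu/2}. \]
Both $\mu$ and $J_1$ are at least a fixed positive multiple of $e$, and $q\geq p$. So part (1) follows from Lemma~\ref{lem:series} once $p$ and $e$ are large.

For part (2), let $e$ be the least multiple of $N$ with $e\geq\deg f$. The polynomial $F-f_e$ is non-constant and squarefree. By Eisenstein's criterion, the hypersurface $X_0^{k_0}+F=f_e$ is geometrically irreducible. It dominates the space of $(X_1,\ldots,X_s)$, so $P=X_0P_\epsilon$ does not vanish identically on it when $p$ is large. By the Lang--Weil bound, which is uniform in $f_e$, it has an $\bbF_q$-point $\mathbf a$ with $P(\mathbf a)\neq0$. Part (1) then gives $r_e(f;\mathbf a)>0$. \qed

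\end{document}
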